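# The Horowitz–Myers conjecture without time symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Horowitz and Myers conjectured that the AdS soliton is the unique spacetime of least energy with its asymptotics. Brendle and Hung proved the time-symmetric form of the conjecture. We prove the spacetime form in spatial dimensions $3\le n\le7$, under their topological hypothesis, for initial data with arbitrary second fundamental form satisfying the dominant energy condition. We also strengthen the inequality by a sharp momentum term. Uniqueness comes from Huang and Lee's improvability alternative, applied in two opposite null directions.

## 1. Introduction

### The result

Let $T=\mathbb R^{n-1}/\Lambda$ be a flat torus with metric $\gamma$. Fix a primitive vector $\xi_0\in\Lambda$ of length $\ell$, and put $\Pi=\xi_0^\perp$. Collapsing the circles parallel to $\xi_0$ gives a projection $T\to T^{n-2}$. The *AdS soliton* is the vacuum spacetime

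$$
\mathbf g_0=-r^2dt^2+\frac{dr^2}{r^2F}+r^2F\,d\xi^2+r^2|dx|^2,\qquad F=1-\frac{a^n}{r^n},\qquad a=\frac{4\pi}{n\ell}.
$$

Here $r\ge a$, $\xi$ is arclength along $\xi_0$, $x\in\Pi$, and $(\xi,x)$ is taken modulo $\Lambda$.

Let $b=z^{-2}(dz^2+\gamma)$. We write $O(z^s)$ for a tensor whose $b$-norm, and that of each of its $b$-covariant derivatives, is bounded by a multiple of $z^s$. We write $O_0(z^s)$ when derivatives are not controlled.

A smooth initial data set $(M^n,g,k)$, connected, oriented and without boundary, is **admissible** if the following hold.

**(A1)** $M$ is the union of a compact manifold with boundary and an end $(0,z_*]\times T$. The projection of the end to $T^{n-2}$ extends smoothly to $M$.

**(A2)** For some $\delta\in(0,1)$,
$$g=b+z^{n-2}Q+O(z^{n+\delta}),\qquad k=z^{n-2}\kappa+O(z^{n+\delta}).$$
Here $Q$ is a smooth tensor on $T$, and $\kappa$ is a smooth tensor on the end with $z$-independent components.

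**(A3)** The dominant energy condition (DEC) $\mu\ge|J|$ holds, where
$$\mu=\tfrac12\big(R_g+n(n-1)+(\operatorname{tr}k)^2-|k|^2\big),\qquad J=\operatorname{div}k-d\operatorname{tr}k .$$

The energy and momentum per unit volume of $T$ are
$$E=\tfrac n2\operatorname{avg}_T\operatorname{tr}_\gamma Q,\qquad P(e)=-\operatorname{avg}_T\kappa(\partial_z,e)\quad(e\in\mathbb R^{n-1}).$$
Let $P_\Pi$ be the restriction of $P$ to $\Pi$. The substitution $r=z^{-1}(1+a^nz^n/4)^{2/n}$ shows that the soliton has energy
$$E_0=-\tfrac12a^n .$$

**Theorem 1.** *Let $3\le n\le7$.*

*(a) Every admissible data set satisfies $E\ge E_0+|P_\Pi|$.*

*(b) If $E=E_0$, then $(M,g,k)$ is the data induced on a spacelike graph $t=\tau$ in the AdS soliton, with $\tau=O(z^{n+1})$.*

*(c) For every value of $P_\Pi$, some admissible data set attains equality in (a).*

### Previous results

Horowitz and Myers [HM, §4.1] stated their conjecture for $n=4$, both for general solutions of Einstein's equations (Conjecture 2) and for time-symmetric ones (Conjecture 3). Perturbative evidence is in [HM, CM], special classes of metrics are treated in [BC+, LZ], and partial uniqueness results are in [GSW, W].

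The best previous results are those of Brendle and Hung. For $3\le n\le7$, under (A1) and the assumption $R_g\ge-n(n-1)$, they proved $E\ge E_0$ [BH1]. They also proved rigidity of $g$ when $T$ is rectangular [BH2]. Their curvature assumption follows from the DEC if $\operatorname{tr}k=0$, but not in general.

The spinorial inequalities for toroidal infinity [CMT] require a spin structure that the soliton does not have. The recent spacetime theorems of [HKLZ, O] concern other asymptotics.

Theorem 1 removes the restriction on $k$, and so proves Conjecture 2 in the class (A1)–(A2). It allows matter, trapped surfaces and non-spin manifolds. The momentum term is new. Part (b) does not use [BH2] and holds for every flat torus. As in [BH1, BH2], we assume that leading asymptotic coefficients exist. We do not treat inner boundaries, and we do not classify equality in (a) when $P_\Pi\neq0$.

### Method

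Huang and Lee [HL] studied Bartnik mass minimizers through the following alternative. After a deformation that lowers the energy, either the DEC can be restored by a compactly supported perturbation, or there is an obstructing lapse–shift pair $(N,X)$. This pair solves the adjoint of the modified linearized constraints of [CH], and also the *null-vector equation* $NJ+|J|X=0$.

We prove this alternative for the functional $E+P(e)$, using convex duality in place of their generic-jet argument. If $E=E_0$, it applies to both $e$ and $-e$. The two null-vector equations force the data to be vacuum, and the resulting Killing fields determine the spacetime.

For (a), we slice by a marginally outer trapped surface (MOTS) and apply the systolic inequality of [BH1] to the slice. There need be no barriers for MOTS in $M$. We create them by a DEC-preserving deformation of an infinite cyclic cover.

## 2. Quoted results

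For a hypersurface with unit normal $\nu$, put $\theta^+=H+\operatorname{tr}_\Sigma k$. A MOTS has $\theta^+=0$. We write $\eta$ for the outward conormal of a boundary.

**Systolic inequality** ([BH1, Theorems 1.1 and 1.2], with their $N$ equal to $n$). Let $3\le n\le7$. Let $\Sigma^{n-1}$ be compact, connected and orientable, with $\partial\Sigma\cong S^1\times T^{n-3}$, and suppose that the projection to $T^{n-3}$ extends over $\Sigma$. If $\rho>0$ and $-2\Delta\rho+(R_\Sigma+n(n-1))\rho\ge0$, then
$$2\sigma^n\inf_{\partial\Sigma}\big(\partial_\eta\log\rho+H_{\partial\Sigma}-(n-1)\big)<(4\pi/n)^n. \tag{1}$$
Here $\sigma$ is the least length of a loop in $\partial\Sigma$ with nonzero degree on the $S^1$ factor.

**Plateau problem** ([E, Theorem 1.1]). Let $n\le7$, and let $\Omega$ be a bounded smooth domain. Suppose a nonempty closed hypersurface $\Gamma\subset\partial\Omega$ divides $\partial\Omega$ into parts $\partial_\pm\Omega$, with $H\pm\operatorname{tr}_{\partial\Omega}k>0$ on their closures for the outward normal. Then there is an open set $U\subset\Omega$, adjacent to $\partial_-\Omega$ and not to $\partial_+\Omega$, whose relative boundary is a smooth embedded MOTS spanning $\Gamma$. Its normal points out of $U$. Moreover $U$ is $\lambda$-minimizing with $\lambda=2n\sup|k|$, meaning
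$$\operatorname{Per}U\le\operatorname{Per}U'+\lambda\operatorname{vol}(U\triangle U')\quad\text{whenever }U\triangle U'\Subset\Omega .$$
When $\Gamma$ runs through parallel cross-sections of a cylindrical part of $\partial\Omega$, the sets $U$ can be chosen nested, because the Perron construction of [E] is monotone [EHLS, §3.2]. We use the compactness and regularity theory of $\lambda$-minimizers in [E, Appendix A].

**Linearization** ([GS], [EHLS, §2]). Let $\Sigma$ be a MOTS, and let $\phi>0$ be a Jacobi field, that is, the variation $\phi\nu$ preserves $\theta^+=0$ to first order. Put $W=k(\nu,\cdot)^\top-\nabla\log\phi$. Then the DEC implies
$$\tfrac12\big(R_\Sigma+n(n-1)\big)\ge|W|^2-\operatorname{div}_\Sigma W. \tag{2}$$

**Comparison.** Let $\partial U$ be a MOTS, and let $D$ lie in $U$ or in its complement. If $H>|\operatorname{tr}_{\partial D}k|$ for the normal pointing into $D$, then $\partial D$ cannot touch $\partial U$ at an interior point.

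## 3. A strictly improving deformation

For $(g',k')=(e^{2w}g,e^wk)$, direct computation gives
$$
\begin{aligned}
e^{2w}\mu'&=\mu+\tfrac{n(n-1)}2(e^{2w}-1)-(n-1)\Delta w-\tfrac{(n-1)(n-2)}2|\nabla w|^2,\\
e^{w}J'&=J+(n-1)k(\nabla w,\cdot).
\end{aligned}\tag{3}
$$
Put $\mathcal Pw=-\Delta w+nw-|k||\nabla w|$. Then
$$e^{2w}(\mu'-|J'|_{g'})\ge\mu-|J|+(n-1)\big(\mathcal Pw-\tfrac{n-2}2|\nabla w|^2\big). \tag{4}$$
Extend $z$ to a smooth positive function on $M$.

**Lemma 2.** *There is a smooth $w_0$, equal to $z^n-z^{n+\delta}$ near infinity, with $\mathcal Pw_0\ge cz^{n+\delta}$ on $M$ for some $c>0$. The conformal change $w=tw_0$ preserves (A2) and $P$, and adds $(n^2-1)t$ to $E$. For small $t>0$ it makes the DEC strict.*

*Proof.* We have $(-\Delta_b+n)z^s=(n-s)(s+1)z^s$. So $u=z^n-z^{n+\delta}$ satisfies
$$\mathcal Pu=\delta(n+1+\delta)z^{n+\delta}+O_0(z^{2n}).$$
Let $\chi$ be smooth, concave and nondecreasing, equal to the identity near $0$, and constant beyond a small value. Put $w_0=\chi(u)$, extended inward as a constant. Then $\mathcal Pw_0\ge\chi'\mathcal Pu+n(\chi-u\chi')>0$, which gives the lower bound. Strictness follows from (4).

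In the coordinate $z(1+tz^n/n)$, the new data satisfy (A2) with the same $\kappa$, and with $Q$ replaced by $Q+\frac{2(n+1)}nt\gamma$. ∎

## 4. Proof of the inequality

It suffices to prove $E+P(e)\ge E_0$ for those unit vectors $e\in\Pi$ for which $\gamma(e,\Lambda)$ is discrete, since they are dense. Suppose instead that
$$E+P(e)<-c_0<E_0 \tag{5}$$
for some $c_0$.

By Lemma 2 we may assume $\mu>|J|$ everywhere. Pulling back a finite cover of $T^{n-2}$ replaces $\Lambda$ by $\mathbb Z\xi_0+q\Lambda$ and does not change $E$, $P$ or $\ell$. Taking $q$ large, we may assume that every noncontractible loop in $T$ has length at least $\ell$.

Split $T^{n-2}=T^{n-3}\times S^1$ so that the last coordinate has differential $\gamma(e,\cdot)$. By (A1), this gives an infinite cyclic cover $\tilde M$ and a function $x:\tilde M\to\mathbb R$. The end lifts to $(0,z_*]\times\mathbb R\times T'$, with coordinates $(z,x,y)$, where $T'=e^\perp/(\Lambda\cap e^\perp)$.

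Fix a small $z_0>0$ and a large $L$. Let $\tilde M_0$ be $\tilde M$ with the part $z<z_0$ of the end removed. On $\tilde M_0$, the function $x$ is proper and has bounded derivatives. Put
$$\Gamma_h=\{z=z_0,\ x=h\},\qquad 0\le h\le L .$$

### 4.1 Creating barriers

The next construction is related to the shielding argument of [LLU]. It uses the fact that rescaling by a large constant makes the cosmological term dominate.

**Lemma 3.** *There are data $(g',k')$ on $\tilde M_0$ satisfying the DEC, equal to $(g,k)$ on $\{|x|\le L+1\}$, with $|k'|_{g'}\le\sup|k|+1$. There is also a bounded domain $\Omega\subset\tilde M_0$ for which the Plateau hypotheses hold for every $\Gamma_h$, with $\partial_\pm\Omega=\partial\Omega\cap\{\pm(x-h)>0\}$.*

*Proof.* Fix a regular value $x_0$ of $x$. Choose $s_*$ so that $(n-1)s_*>|H|+|\operatorname{tr}_{\{x=x_0\}}k|$ on that level set in $\tilde M_0$. Fix a smooth $s_0:\mathbb R\to[0,s_*]$, equal to $0$ on $(-\infty,0]$ and to $s_*$ on $[1,\infty)$. For $L'>L+1$, put
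$$s=s_0(x-L')-s_0(-x-L').$$

The data $(g,k+sg)$ satisfy $\mu-|J|-\frac{n(n-1)}2\ge-C'$ on $\tilde M_0$, with $C'$ independent of $L'$. Choose $w_*>0$ with $C'e^{-2w_*}<\frac{n(n-1)}2$ and $\sqrt n\,s_*e^{-w_*}\le1$.

Now take $L'$ large. Let $w=w(x)\in[0,w_*]$ vanish for $|x|\le L+1$ and equal $w_*$ for $|x|\ge L'$, with $|w'|+|w''|$ as small as we wish. Put
$$g'=e^{2w}g,\qquad k'=e^w(k+sg).$$
By periodicity, $\mu-|J|$ has a positive lower bound on $\tilde M_0$. So (4) gives the DEC for $|x|\le L'$. For $|x|\ge L'$,
$$\mu'-|J'|\ge\tfrac{n(n-1)}2-C'e^{-2w_*}>0 .$$

Choose deck translates $x_\pm$ of $x_0$ with $\pm x_\pm>L'+2$. Let $\Omega$ be the component of $\{x_-<x<x_+\}$ adjacent to $\{z=z_0\}$. On each face, with outward $g$-unit normal $\nu$ and tangential traces,
$$e^w(H'\pm\operatorname{tr}k')=H\pm\operatorname{tr}k+(n-1)(\partial_\nu w\pm s).$$
This is positive on $\{x=x_\pm\}$ by the choice of $s_*$. On $\{z=z_0\}$ we have $H=n-1+O(z_0^n)$, so it is positive wherever $\pm s\ge0$.

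The two corners are convex, and the faces meeting at each corner satisfy the same inequality. Rounding them preserves the inequalities, as in [EHLS, §3.2]. ∎

We now work in $(\Omega,g',k')$. **For the rest of Section 4, the constants $c,C,C_j,A,\varrho,z_1,z_2,z_3$ are independent of $z_0$, $L$ and $h$.** We may take $\lambda$ independent of them too.

### 4.2 The Plateau solutions near their boundary

Put
$$\psi_\pm(z)=\big(z^n\pm z^{n+\delta/2}\big)-\big(z_0^n\pm z_0^{n+\delta/2}\big).$$

**Lemma 4.** *There is $z_1>0$ such that, for small $z_0$, every Plateau solution $U$ for $\Gamma_h$ has the form $\{x<h+f(z,y)\}$ in the box $\{z_0<z<z_1,\ |x-h|<z_1\}$. Moreover*
$$f(z_0,\cdot)=0,\qquad|\partial^jf|\le C_jz^{n-j}\quad(j\ge0). \tag{6}$$

*Proof.* Let $\Sigma$ be the MOTS bounding $U$. Fix a small $\varrho<1/2$, and consider the half-cylinders
$$(x-h\mp\varrho)^2+z^2<R^2,\qquad z_0<R\le\varrho .$$
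In the metric $b$, their boundaries have bounded second fundamental form and inward mean curvature $(n-2)z/R\ge z$. This dominates the $O(z^n)$ contributions of $g-b$ and $k$. Their closures miss $\Gamma_h$, and they miss $\Sigma$ when $R$ is near $z_0$.

By comparison, they miss $\Sigma$ for all $R\le\varrho$. So in $\{z\le\varrho,\ |x-h|\le\varrho\}$, the surface lies in $|x-h|\le z^2/\varrho$. The set $U$ contains the part of the box to the left of this region and misses the part to the right.

Next take $z_2\ll\varrho$, $z_0\le z_2/2$ and $A=2z_2^{2-n}/\varrho$. Then $u=A\psi_-$ satisfies $u(z_2)\ge z_2^2/\varrho$ and $0\le u'\le1$ on $[z_0,z_2]$. The graphs $x=h\pm(u+s)$, with normal pointing away from $x=h$, have $b$-mean curvature
$$(1+u'^2)^{-3/2}\big(-zu''+(n-1)u'(1+u'^2)\big)\ge cz^{n-1+\delta/2}.$$
This again dominates $O(z^n)$. Slide $s$ from $z_2^2/\varrho$ down to $0$. While $s>0$, no contact with $\Sigma$ can occur at $z=z_0$ or $z=z_2$. Comparison therefore gives
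$$|x-h|\le A\psi_-(z)\le Cz^{n-1}(z-z_0)\quad\text{on }\Sigma\cap\{z\le z_2,\ |x-h|\le\varrho\}.$$

Rescale the coordinate ball of radius $\epsilon(z-z_0)$ about $(z,h,y)$ to unit size. The metric is nearly Euclidean, and $\lambda$ becomes at most $C\epsilon$. Outside a slab of width $Cz^{n-1}/\epsilon$, the set $U$ agrees with a half-space. Fix $\epsilon$ small and then $z_1$ small. The regularity theorem for $\lambda$-minimizers shows that $\Sigma$ is a single graph with small gradient for $z_0<z<2z_1$.

Near $z=\bar z$, rescale the coordinates and $f$ by $1/\bar z$. The rescaled function has size $O_0(\bar z^{n-1})$ and vanishes on the flat boundary. It solves a uniformly elliptic prescribed mean curvature equation with inhomogeneous term $O(\bar z^n)$. Interior and boundary $C^{1,\alpha}$ estimates, followed by Schauder estimates, give (6). ∎

### 4.3 Choosing the height

We adapt the height-picking idea of [EHLS], using a pigeonhole argument on a long interval. Put
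$$m=\tfrac n2\operatorname{tr}_\gamma Q-\kappa(\partial_z,\partial_x),\qquad\bar m(h)=\operatorname{avg}_{T'}m(h,\cdot).$$
The function $\bar m$ is periodic with mean $E+P(e)$.

**Lemma 5.** *For small $z_0$ and suitable $L$, there is a compact connected two-sided MOTS $\Sigma$ with boundary some $\Gamma_h$, satisfying (6), which carries a Jacobi field $\phi>0$. On the graphical part, $\phi=v\langle\partial_x,\nu\rangle$, where*
$$|v-1|\le C(z^n-z_0^n)\quad\text{for }z_0\le z\le2z_0, \tag{7}$$
$$\bar m(h)+z_0^{1-n}\operatorname{avg}_{T'}\partial_zv(z_0,\cdot)\le E+P(e)+z_0 . \tag{8}$$

*Proof.* For a Plateau solution at height $h$, define
$$\mathcal F(U)=z_0^{1-n}\operatorname{avg}_{T'}\partial_zf(z_0,\cdot)+\int_0^h\big(\bar m-E-P(e)\big).$$
By (6) and periodicity, $|\mathcal F|\le C$. Take $L=2C/z_0$.

For each integer $i$, choose nested solutions at the heights $jL/i$, $0\le j\le i$. Some consecutive pair $U_i^-\subset U_i^+$, at heights $h_i^\pm$, satisfies
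$$\tfrac iL\big(\mathcal F(U_i^+)-\mathcal F(U_i^-)\big)\le z_0. \tag{9}$$
Put $v_i=\frac iL(h_i^++f_i^+-h_i^--f_i^-)$. For large $i$ we have $v_i\ge0$. At $z=z_0$ we have $v_i=1$ and $\operatorname{avg}\partial_zv_i\le Cz_0^{n-1}$.

*A uniform bound for $v_i$.* Subtracting the two MOTS equations and multiplying by $z$ gives a linear equation
$$\mathcal Lv_i:=-z^2(\partial_z^2+\Delta_y)v_i+(n-1)z\,\partial_zv_i+\mathcal Ev_i=0,$$
where
$$|\mathcal Eu|\le Cz^n\big(z^2|\partial^2u|+z|\partial u|\big)+Cz^{n+\delta}|u| .$$
To see this, note that $\theta^+$ is a smooth function of $\partial f$, $z\partial^2f$ and the components of $z^2g$, $z\partial(z^2g)$ and $z^2k$. By (A2), applying $z\partial_x$ to the last three gives $O(z^{n+\delta})$. The other coefficients are controlled by (A2) and (6).

Consequently
$$\mathcal L\psi_\pm=\mp\tfrac\delta2\big(n+\tfrac\delta2\big)z^{n+\delta/2}+O_0(z^{2n}).$$
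Fix $z_3<z_1/2$ so that $\mp\mathcal L\psi_\pm>|\mathcal L1|$ for $z\le z_3$, and assume $z_0<z_3/2$. The function $1+\psi_-$ is a positive strict supersolution, so the comparison principle holds on $[z_0,z_3]\times T'$.

For $A\ge1$, the function $1+A\psi_+$ is a subsolution. If $v_i\ge1+A\psi_+$ on all of $\{z=z_3\}$, then $\partial_zv_i\ge nAz_0^{n-1}$ at $z=z_0$. This is impossible for large $A$. So $\min_{z=z_3}v_i\le C$, and Harnack's inequality gives $\max_{z=z_3}v_i\le C$. Comparison with $1\pm A\psi_-$ now yields
$$|v_i-1|\le C\psi_-\le C(z^n-z_0^n)\quad\text{on }[z_0,z_3]\times T'. \tag{10}$$

*Passing to the limit.* Let $i\to\infty$ with $z_0$ fixed, along a subsequence with $h_i^\pm\to h$. Near $\Gamma_h$ the surfaces are controlled by (6). They stay uniformly away from the rest of $\partial\Omega$, since small inward perturbations of a strict barrier are strict barriers. In the interior, compactness and regularity of $\lambda$-minimizers and Schauder estimates apply. So the surfaces subconverge smoothly, with multiplicity one, to MOTS bounding sets $U^-\subset U^+$.

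By (10), the two limits agree near $\Gamma_h$. By the strong maximum principle, their components through $\Gamma_h$ coincide. Call this component $\Sigma$.

Choose a vector field $Z$ transverse to $\Sigma$ and equal to $\partial_x$ near the graphical part. Write both sequences as graphs over $\Sigma$ along the flow of $Z$. The difference of the graph functions, multiplied by $i/L$, extends $v_i$. It is nonnegative and solves a linear elliptic equation whose coefficients converge to those of the linearized MOTS equation.

By (10), Harnack's inequality and Schauder estimates, a subsequence converges smoothly to some $v>0$. Then $\phi=v\langle Z,\nu\rangle$ is a Jacobi field. The estimates (10) and (9) give (7) and (8). ∎

### 4.4 The contradiction

By (6), $|\partial f|^2=O(z^{2n-2})$, and $2n-2\ge n+\delta$. So near its boundary the metric of $\Sigma$ agrees with that of $\{x=h\}$ up to $O(z^{n+\delta})$. Also
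$$\langle\partial_x,\nu\rangle=z^{-1}\big(1+\tfrac12z^nQ_{xx}+O(z^{n+\delta})\big).$$
Thus on $\partial\Sigma$, up to errors $O_0(z_0^{n+\delta})$,
$$
\begin{aligned}
H_{\partial\Sigma}&=n-2-\tfrac n2z_0^n(\operatorname{tr}_\gamma Q-Q_{xx}),\\
\partial_\eta\log\phi&=1-\tfrac n2z_0^nQ_{xx}-z_0\partial_zv,\\
k(\nu,\eta)&=-z_0^n\kappa(\partial_z,\partial_x).
\end{aligned}
$$
With $W$ as in (2), define
$$B:=z_0^{-n}\big(H_{\partial\Sigma}-\langle W,\eta\rangle-(n-1)\big)-c_0=-m-z_0^{1-n}\partial_zv-c_0+O_0(z_0^\delta).$$
By (5), (7) and (8), $|B|\le C$ and $\operatorname{avg}_{T'}B\ge c>0$ for small $z_0$.

We claim that the quadratic form
$$\mathcal Q(\zeta)=\int_\Sigma\Big(|\nabla\zeta|^2+\tfrac12\big(R_\Sigma+n(n-1)\big)\zeta^2\Big)+\int_{\partial\Sigma}\big(H_{\partial\Sigma}-(n-1)-c_0z_0^n\big)\zeta^2$$
is nonnegative. Write $\zeta=\phi u$. By (2) and integration by parts,
$$\mathcal Q(\zeta)\ge\int_\Sigma\phi^2\big|\nabla u+u\,k'(\nu,\cdot)^\top\big|^2+z_0^n\int_{\partial\Sigma}B\phi^2u^2 .$$

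Keep only the collar $\mathcal C=[z_0,2z_0]\times T'$ in the first integral. Using flat measures, put $D=\int_{\mathcal C}|\partial u|^2$, and let $\bar u$ be the mean of $u$ on $\mathcal C$. We obtain
$$\mathcal Q(\zeta)\ge cz_0^{1-n}D-Cz_0^{n-1}\int_{\mathcal C}u^2+\int_{T'}\big(B+O_0(z_0^n)\big)u(z_0,\cdot)^2 .$$
The Poincaré and trace inequalities give
$$\int_{\mathcal C}(u-\bar u)^2\le CD,\qquad\int_{T'}\big(u(z_0,\cdot)-\bar u\big)^2\le CD/z_0 .$$
Therefore
$$\mathcal Q(\zeta)\ge(cz_0^{1-n}-Cz_0^{-1})D+(c-Cz_0^n)\bar u^2 .$$
Since $n\ge3$, this is nonnegative for small $z_0$, as claimed.

The first eigenfunction $\rho>0$ of $\mathcal Q$ therefore satisfies
$$-2\Delta\rho+(R_\Sigma+n(n-1))\rho\ge0,\qquad\partial_\eta\log\rho+H_{\partial\Sigma}-(n-1)=c_0z_0^n .$$
The map $\Sigma\to M\to T^{n-3}$ extends the projection of $\partial\Sigma\cong T'\cong S^1\times T^{n-3}$. Also $\sigma\ge(1-Cz_0^n)\ell/z_0$. Letting $z_0\to0$ in (1) gives $2c_0\ell^n\le(4\pi/n)^n$, that is, $-c_0\ge E_0$. This contradicts (5) and proves Theorem 1(a). ∎

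## 5. The improvability alternative

For a variation $(\dot g,\dot k)$, the modified linearized constraint operator of [CH] is
$$\mathcal A(\dot g,\dot k)=\big(\dot\mu,\ \dot J-\tfrac12\dot g(J,\cdot)\big).$$
Its formal adjoint equation $\mathcal A^*(N,X)=0$ has the form
$$
\begin{aligned}
\mathcal L_Xg&=-2Nk,\\
\nabla^2N-(\Delta N)g-N\operatorname{Ric}&=k*k*N+\nabla k*X+k*\nabla X,
\end{aligned}\tag{11}
$$
where $*$ denotes contractions.

These equations express $\nabla^2N$ and $\nabla^2X$ linearly in terms of the 1-jet of $(N,X)$ [HL, §3]. Hence distributional solutions are smooth, and a solution is determined by its 1-jet at one point.

**Lemma 6.** *Every solution of (11) satisfies $N=c/z+O(z^{n-1})$ and $X=X_\infty+O(z^{n-1})$ for constants $c\in\mathbb R$ and $X_\infty\in\mathbb R^{n-1}$.*

*Proof.* Let $\mathcal Y$ consist of $N$, $dN$, $X$ and the skew part of $\nabla X$. Along the vertical geodesics $z=e^{-s}$, in a $b$-parallel frame,
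$$\mathcal Y'=(\mathcal M+O(e^{-ns}))\mathcal Y .$$
The constant matrix $\mathcal M$ interchanges $N$ with $N'$, interchanges each horizontal component of $X$ with its derivative, and annihilates the other components. It has norm one. Gronwall's inequality and differentiation of (11) give $\mathcal Y=O(z^{-1})$.

It follows that $\nabla_b^2N-Nb$ and $\mathcal L_Xb$ are $O(z^{n-1})$. In coordinates, with $u=zN$, this reads
$$\partial_i\partial_ju-z^{-1}u_z\delta_{ij}=O(z^{n-2}),\qquad\partial_iX^j+\partial_jX^i-2z^{-1}X^z\delta_{ij}=O(z^{n-1}).$$
Let $p,q$ denote indices tangent to $T$.

The $zz$ equation for $u$ gives $u_z/z=\beta+O_0(z^{n-2})$, and so $u=u_0+\frac12\beta z^2+O_0(z^n)$, for functions $u_0,\beta$ on $T$. The tangential equations give $\partial_p\partial_qu_0=\beta\delta_{pq}$ as distributions. Since $\dim T\ge2$, Fourier expansion shows that $u_0$ is constant and $\beta=0$.

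The $zz$ equation for $X$ gives $X^z=\alpha z+\epsilon$, with $\alpha$ a function on $T$, $\epsilon=O_0(z^n)$ and $\partial_p\epsilon=O_0(z^{n-1})$. The mixed equations then give $\partial_zX^p=-z\partial_p\alpha+O_0(z^{n-1})$. So $X^p$ has a limit, which satisfies $\partial_pX^q_\infty+\partial_qX^p_\infty=2\alpha\delta_{pq}$. Again $X_\infty$ is constant and $\alpha=0$.

This proves the $O_0$ estimates. Interior elliptic estimates give the derivative bounds. ∎

The next proposition is our version of the Huang–Lee alternative. In the asymptotically flat setting, causality of the pair was proved by Hirsch and Huang [HH].

**Proposition 7.** *Let $(M,g,k)$ be admissible, with $E+P(e)=E_0$ for a unit vector $e\in\Pi$. Then (11) has a solution with*
$$N>0,\qquad N\ge|X|,\qquad N\mu+J(X)=0,\qquad X_\infty=e .$$
*In particular, $\mu=|J|$ and $NJ+|J|X=0$.*

*Proof.* Consider triples $\mathbf v=(\dot g,\dot k,\alpha)$ of the following kind. The tensor $\dot g$ is smooth with compact support, $\alpha\in\mathbb R$, and $\dot k$ is smooth with
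$$\dot k=-z^{n-2}(dz\otimes\zeta+\zeta\otimes dz)\quad\text{near infinity},$$
for some constant one-form $\zeta$ on $T$. Put
$$g_t=e^{2t\alpha w_0}(g+t\dot g),\qquad k_t=e^{t\alpha w_0}(k+t\dot k).$$
These data satisfy (A1) and (A2). Their value of $E+P(e)$ is $E_0+t\,l(\mathbf v)$, where
$$l(\mathbf v)=(n^2-1)\alpha+\zeta(e).$$

For a section $s=(s^0,s^1)$ of $\mathbb R\oplus T^*M$, write $s\succeq0$ if $s^0\ge|s^1|_g$ everywhere. The DEC for $(g_t,k_t)$ is equivalent to $\Phi_t\succeq0$, where
$$\Phi_t=\big(e^{2t\alpha w_0}\mu_t,\ e^{t\alpha w_0}J_t\circ(1+tg^{-1}\dot g)^{-1/2}\big).$$
By (3),
$$\Phi_t=\Phi_0+t\mathbf A\mathbf v+O_0(t^2z^{2n}),\qquad\mathbf A\mathbf v=\mathcal A(\dot g,\dot k)+\alpha s_0,$$
with $s_0=(n-1)\big(-\Delta w_0+nw_0,\ k(\nabla w_0,\cdot)\big)$. Near infinity, $\dot k$ is trace-free and divergence-free for $b$. Hence $\mathcal A(\dot g,\dot k)=O(z^{2n})$.

Let $\mathcal B$ be the space of continuous sections with $\|s\|=\sup z^{-n-\delta}|s|<\infty$. Consider the convex cone
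$$\mathcal K=\{s\in\mathcal B:\ s+R\Phi_0\succeq0\text{ for some constant }R\ge0\}.$$
By Lemma 2,
$$C\|s\|s_0\pm s\succeq0\quad\text{for all }s\in\mathcal B. \tag{12}$$

Suppose $\mathbf A\mathbf v\in\mathcal K$, and let $\epsilon>0$. For the triple $\mathbf v+(0,0,\epsilon)$ and small $t>0$,
$$\Phi_t=(1-tR)\Phi_0+t(\mathbf A\mathbf v+R\Phi_0)+t\epsilon s_0+O_0(t^2z^{2n})\succeq0 .$$
Applying Theorem 1(a) and letting $\epsilon\to0$ gives $l(\mathbf v)\ge0$. In particular $l$ vanishes on $\ker\mathbf A$. So it defines a functional on the range of $\mathbf A$, nonnegative on the part of that range in $\mathcal K$.

By (12), $\mathcal B=\operatorname{range}\mathbf A+\mathcal K$. The M. Riesz extension theorem therefore extends this functional to a linear functional $\hat l$ on $\mathcal B$ that is nonnegative on $\mathcal K$. By (12), $\hat l$ is bounded.

On compactly supported sections, $\hat l$ is a measure that annihilates $\mathcal A(\dot g,\dot k)$ for all compactly supported variations. Hence on such sections
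$$\hat l(s)=\frac1{|T|}\int_M\big(Ns^0+s^1(X)\big) \tag{13}$$
for a smooth solution $(N,X)$ of (11). Positivity of $\hat l$ gives $N\ge|X|$. For compactly supported $\chi$, both $\chi\Phi_0$ and $-\chi\Phi_0$ lie in $\mathcal K$. This gives $N\mu+J(X)=0$.

Since $2n>n+\delta$, the section $\mathcal A(0,\dot k)$ is the limit in $\mathcal B$ of its cutoffs. So (13) applies to it. Integrating by parts and using (11) and Lemma 6,
$$\zeta(e)=\frac1{|T|}\lim_{\epsilon\to0}\int_{\{z=\epsilon\}}\big(\dot k-(\operatorname{tr}\dot k)g\big)(X,\eta)=\zeta(X_\infty).$$
Thus $X_\infty=e$.

If $N$ vanished at a point, then $|X|\le N$ would force the whole 1-jet to vanish there, contradicting $X_\infty=e$. So $N>0$. The last assertion follows from
$$0=N\mu+J(X)\ge N\mu-|J||X|\ge0 .\qquad∎$$

## 6. Proof of rigidity

Assume $E=E_0$. By Theorem 1(a), $P_\Pi=0$. Fix a unit vector $e\in\Pi$. Proposition 7 gives pairs $Y_\pm=(N_\pm,X_\pm)$ for $\pm e$. Their limits at infinity show that
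$$Y_+\text{ is not a positive constant multiple of }Y_-. \tag{14}$$

### Step 1. The data are vacuum

On the open set where $J\ne0$, the two null-vector equations give $Y_+=\omega Y_-$, with $\omega=N_+/N_->0$. The first equation of (11) then gives
$$d\omega\otimes X_-^\flat+X_-^\flat\otimes d\omega=0 .$$
Since $X_-\neq0$ there, $\omega$ is locally constant. If this set were nonempty, uniqueness from 1-jets would contradict (14). Thus $\mu=|J|=0$.

Let $(N,X)$ be the positive multiple of $Y_++Y_-$ for which
$$N=z^{-1}+O(z^{n-1}),\qquad X=O(z^{n-1}).$$
On $\mathbb R\times M$, form the Killing development
$$\mathbf g=-N^2dt^2+g_{ij}(dy^i+X^idt)(dy^j+X^jdt).$$
It induces $(g,k)$ on $\{t=0\}$. Since $\mu=0$, $J=0$ and (11) holds, it satisfies $\operatorname{Ric}_{\mathbf g}=-n\mathbf g$. This is the case $J=0$ of [HL, §6.1].

### Step 2. The field $\partial_t$ is timelike everywhere

Put $\Psi=N^2-|X|^2\ge0$, and suppose that the compact set $K=\{\Psi=0\}$ is nonempty. We first show that $K$ is invariant under the flows of vector fields orthogonal to $X$. A related property of null sets appears in [HH].

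Let $\mathbf F=\boldsymbol\nabla(\partial_t)^\flat$. Let $\mathbf F^\top$ be its restriction to $TM$, and let $\mathbf n$ be the unit normal. The Bochner formula gives
$$\Box\Psi=2n\Psi-2|\mathbf F^\top|^2+4|\mathbf F(\cdot,\mathbf n)|^2 .$$
On $TM$ we have $N\mathbf F(\cdot,\mathbf n)=-\frac12d\Psi-\mathbf F^\top(\cdot,X)$. Since $\mathbf F^\top$ is skew and $|X|\le N$, we also have $2|\mathbf F^\top(\cdot,X)|^2\le N^2|\mathbf F^\top|^2$. Hence near $K$,
$$(g^{ij}-N^{-2}X^iX^j)\,\partial_i\partial_j\Psi\le C(\Psi+|d\Psi|).$$

Suppose a closed coordinate ball meets $K$ only at a boundary point $p$, with conormal $\nu$ there. If $\nu$ is not proportional to $X^\flat$, the principal symbol above is positive on $\nu$. Hopf's barrier then gives $d\Psi(p)\ne0$, which is impossible at a minimum.

So every vector field orthogonal to $X$ is annihilated by all exterior conormals of $K$. Bony's theorem [B, §2] says that the flow of such a field preserves $K$.

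On $K$, equality holds in $|X_++X_-|\le N_++N_-$. Thus $X_\pm=N_\pm\hat X$ there, where $\hat X=X/N$ is a unit vector. Let $p$ maximize $\omega=N_+/N_-$ on $K$, and put
$$(N',X')=Y_+-\omega(p)Y_- .$$
On $K$ this pair equals $(\omega-\omega(p))Y_-$, so it vanishes at $p$.

Every vector $u\perp\hat X(p)$ is tangent to a curve in $K$ through $p$. By maximality, $\nabla_uX'=0$. By (11), $\nabla X'$ is skew at $p$. A skew form whose kernel contains a hyperplane is zero, so $\nabla X'(p)=0$.

Finally, the functions $N_\pm-|X_\pm|\ge0$ vanish at $p$. So $dN_\pm=\langle\nabla X_\pm,\hat X\rangle$ there, and hence $dN'(p)=0$. The whole 1-jet of $(N',X')$ vanishes, contradicting (14). Therefore $\Psi>0$.

### Step 3. The development is static

Put $V=\sqrt\Psi$, $\vartheta=X^\flat/\Psi$ and $\hat g=g+\Psi\,\vartheta\otimes\vartheta$. Then
$$\mathbf g=-V^2(dt-\vartheta)^2+\hat g,$$
with $V=z^{-1}+O(z^{n-1})$, $\vartheta=O(z^{n+1})$ and $\hat g=g+O(z^{2n})$. From now on all operators refer to $\hat g$.

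We use Lichnerowicz's classical argument in the following form. For a one-form $\beta$ on $M$,
$$\beta=O(z^{n+1})\ \text{ and }\ \operatorname{div}(V^3d\beta)=0\quad\Longrightarrow\quad d\beta=0 . \tag{15}$$
Indeed, integration by parts expresses $\int V^3|d\beta|^2$ as the limit of boundary terms of size $z^{-3}z^{2n+2}z^{1-n}=z^n$.

The mixed Einstein equations for $\mathbf g$ are $\operatorname{div}(V^3d\vartheta)=0$. So $d\vartheta=0$, and the remaining equations become
$$\nabla^2V=V(\operatorname{Ric}+n\hat g),\qquad\Delta V=nV. \tag{16}$$
In particular $R_{\hat g}=-n(n-1)$. So $(M,\hat g,0)$ is admissible and has energy $E_0$.

### Step 4. Splitting

Apply Proposition 7 to $(M,\hat g,0)$ and an orthonormal basis $e_1,\dots,e_{n-2}$ of $\Pi$. We obtain Killing fields $Z_\alpha=e_\alpha+O(z^{n-1})$ of $\hat g$. The function $Z_\alpha V$ solves $\Delta u=nu$ and is $O(z^{n-2})$. By the maximum principle, $Z_\alpha V=0$.

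Put $\beta_\alpha=V^{-2}Z_\alpha^\flat$. For a Killing field $Z$ and $\beta=V^{-2}Z^\flat$,
$$\tfrac12V^3(d\beta)_{ij}=V\nabla_iZ_j-V_iZ_j+V_jZ_i .$$
The divergence of the right side is $(\nabla^2V-V\operatorname{Ric}-(\Delta V)\hat g)(Z,\cdot)$, which vanishes by (16).

Also $\beta_\alpha=\gamma(e_\alpha,\cdot)+O(z^{n+1})$. By (A1), $\gamma(e_\alpha,\cdot)$ extends to a closed form on $M$. Applying (15) to the difference gives $d\beta_\alpha=0$.

Thus each $Z_\alpha$ is a Killing field of $V^{-2}\hat g$ with closed dual form, and so is parallel for that metric. By their asymptotics, these fields are orthonormal for it. (A splitting of the same conformal metric is used in [GSW].)

On the universal cover, write $\beta_\alpha=dx^\alpha$. The complete commuting flows of the $Z_\alpha$ identify the cover with $S\times\mathbb R^{n-2}$, and
$$\hat g=g_S+V^2|dx|^2 .$$
Here $S$ is a complete simply connected surface, and $V$ is a function on $S$.

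### Step 5. Identification

On $TS$ we have $\operatorname{Ric}=K_Sg_S-(n-2)V^{-1}\nabla_S^2V$. So by (16), $\nabla_S^2V$ is pure trace. Rotating $\nabla V$ by a right angle therefore gives a nontrivial Killing field on $S$.

The function $V$ is proper on $M$, so it attains a minimum $a_1>0$ and is unbounded. The Killing field vanishes at a minimum point. Hence $S$ is a rotationally symmetric plane about that point, with
$$V=V(s),\qquad g_S=ds^2+\big(V'(s)/V''(0)\big)^2d\varphi^2,\qquad\varphi\in\mathbb R/2\pi\mathbb Z .$$

The equation $\Delta V=nV$ becomes $2V''+(n-2)V'^2/V=nV$. Integrating,
$$V'^2=V^2(1-a_1^n/V^n),\qquad V''(0)=na_1/2 .$$
With $r=V$ and $\xi=2\varphi/(na_1)$, the metric $\hat g$ is the soliton metric with parameter $a_1$.

Deck transformations preserve $V$, the $Z_\alpha$ and the orientation. So they are translations in $(\xi,x)$. No nontrivial one is a pure $\xi$-translation, since that would fix the axis. The level sets $\{V=r\}\subset M$, with metrics $r^{-2}\hat g$, converge to $(T,\gamma)$. Their $\xi$-circles converge to the simple closed geodesics orthogonal to $\Pi$. Hence $4\pi/(na_1)=\ell$, and $(M,\hat g)$ is the static slice of $\mathbf g_0$.

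The closed form $\vartheta$ has zero periods on $T$ because it decays, and $H_1(T)\to H_1(M)$ is onto. So $\vartheta=-d\tau$ with $\tau=O(z^{n+1})$. In the time coordinate $t+\tau$ we have $\mathbf g=\mathbf g_0$, and the original slice is the graph of $\tau$. This proves Theorem 1(b). ∎

## 7. Sharpness

The examples are analogues of the pp-waves in [HL, §2], obtained by the construction of [GV].

Let $G(r)$ be smooth and nondecreasing, zero near $r=a$, and equal to a constant $G_\infty\ge0$ for large $r$. Define $\Theta\ge0$ by $r^{n+1}F\,\Theta'=-2G$ and $\Theta(\infty)=0$. Let $x^1$ be the coordinate along a unit vector $e\in\Pi$, and put
$$\mathbf g=\mathbf g_0+r^2\Theta\,(dt-dx^1)^2 .$$
Then
$$\operatorname{Ric}_{\mathbf g}+n\mathbf g=-\tfrac12r^2(\Box_{\mathbf g_0}\Theta)(dt-dx^1)^2=\tfrac12r^{3-n}G'\,(dt-dx^1)^2 .$$
This is null dust of nonnegative density, so the slice $t=0$ satisfies the DEC.

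Since $\Theta=\frac2nG_\infty z^n+O(z^{2n})$, the slice is admissible. Its tensor $Q$ exceeds that of the soliton by $\frac2nG_\infty(dx^1)^2$, and $\kappa=G_\infty(dz\otimes dx^1+dx^1\otimes dz)$. Therefore
$$E=E_0+G_\infty,\qquad P=-G_\infty\,\gamma(e,\cdot).$$
This proves Theorem 1(c). ∎

## References

- **[BC+]** H. Barzegar, P. T. Chruściel, M. Hörzinger, M. Maliborski, L. Nguyen, *On the energy of the Horowitz–Myers metrics*, Phys. Rev. D 101 (2020), 024007.
- **[B]** J.-M. Bony, *Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés*, Ann. Inst. Fourier 19 (1969).
- **[BH1]** S. Brendle, P.-K. Hung, *Systolic inequalities and the Horowitz–Myers conjecture*, arXiv:2406.04283.
- **[BH2]** S. Brendle, P.-K. Hung, *The rigidity statement in the Horowitz–Myers conjecture*, arXiv:2504.16812.
- **[CMT]** P. T. Chruściel, D. Maerten, P. Tod, *Rigid upper bounds for the angular momentum and centre of mass of non-singular asymptotically anti-de Sitter space-times*, arXiv:gr-qc/0606064.
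- **[CM]** N. Constable, R. Myers, *Spin-two glueballs, positive energy theorems and the AdS/CFT correspondence*, JHEP 10 (1999), 037.
- **[CH]** J. Corvino, L.-H. Huang, *Localized deformation for initial data sets with the dominant energy condition*, Calc. Var. PDE 59 (2020).
- **[E]** M. Eichmair, *The Plateau problem for marginally outer trapped surfaces*, J. Differential Geom. 83 (2009); arXiv:0711.4139.
- **[EHLS]** M. Eichmair, L.-H. Huang, D. A. Lee, R. Schoen, *The spacetime positive mass theorem in dimensions less than eight*, J. Eur. Math. Soc. 18 (2016), 83–121.
- **[GS]** G. Galloway, R. Schoen, *A generalization of Hawking's black hole topology theorem to higher dimensions*, Comm. Math. Phys. 266 (2006).
- **[GSW]** G. Galloway, S. Surya, E. Woolgar, *On the geometry and mass of static, asymptotically AdS spacetimes, and the uniqueness of the AdS soliton*, Comm. Math. Phys. 241 (2003).
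- **[GV]** D. Garfinkle, T. Vachaspati, *Cosmic-string traveling waves*, Phys. Rev. D 42 (1990).
- **[HH]** S. Hirsch, L.-H. Huang, *Monotonicity of causal Killing vectors and geometry of ADM mass minimizers*, arXiv:2510.10306.
- **[HKLZ]** S. Hirsch, M. Khuri, M. Lesourd, Y. Zhang, *The hyperboloidal and spacetime positive mass theorem in all dimensions*, arXiv:2604.24746.
- **[HM]** G. Horowitz, R. Myers, *The AdS/CFT correspondence and a new positive energy conjecture for general relativity*, arXiv:hep-th/9808079.
- **[HL]** L.-H. Huang, D. A. Lee, *Bartnik mass minimizing initial data sets and improvability of the dominant energy scalar*, J. Differential Geom. 126 (2024).
- **[LLU]** D. A. Lee, M. Lesourd, R. Unger, *Density and positive mass theorems for incomplete manifolds*, Calc. Var. PDE 62 (2023).
- **[LZ]** Z. Liang, X. Zhang, *The positive energy conjecture for a class of AHM metrics on $\mathbb R^2\times\mathbb T^{n-2}$*, arXiv:2109.06015.
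- **[O]** OpenAI, *The nonmaximal anti-de Sitter Penrose inequality and original-data rigidity*, preprint (2026), github.com/openai/math.
- **[W]** E. Woolgar, *The rigid Horowitz–Myers conjecture*, arXiv:1602.06197.
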